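# Non-Einstein critical metrics of the $L^2$ norm of curvature on ruled surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every oriented $S^2$-bundle over a closed oriented surface carries infinitely many non-Einstein metrics of positive scalar curvature which are critical for the $L^2$ norm of the curvature tensor.

*MS Classification: 53C25, 58E11, 53C55. Key words and phrases: quadratic curvature functional, critical metric, Bach tensor, ruled surface, conformally Kähler metric.*

**0. Introduction.** On a compact four-manifold $M$ the functional $\mathcal R(g)=\int_M|R|^2dv$, where $R$ is the curvature tensor of $g$, is scale invariant. The study of its critical points goes back to Berger [Bg] and is surveyed in [Bes, 4.H]. Two classes of critical points are classical: Einstein metrics and scalar-flat half conformally flat metrics. Both consist of absolute minima (see [L-1]). It is an old problem whether a compact four-manifold can carry any other critical metric, and as far as we know no example has been found. A non-Einstein critical metric in dimension three was given in [La]. Four-dimensional homogeneous solutions of the Euler–Lagrange equation, with no compactness assumption, were classified in [B-C-G-V].

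Up to topological terms and a constant factor, $\mathcal R$ is the member $t=1$ of the family $\mathcal F_t=\int(|W|^2+\frac t{24}\tau^2)dv$, where $W$ is the Weyl tensor and $\tau$ is the scalar curvature. More is known for other values of $t$. Kähler metrics of constant scalar curvature are critical for $t=-2$. Critical points for $t=0$ were found on ruled surfaces in [H-S] and [T] (see also [L-2]). Gursky and Viaclovsky [G-V] obtained non-Einstein critical metrics on connected sums for $t$ near certain negative values. The equations for $U(2)$-invariant critical metrics were studied in [N-W].

In this paper we solve the problem for $\mathcal R$. Let $M_k$ be the $\mathbb{CP}^1$-bundle $\mathbb P(\mathcal L\oplus\mathcal O)$ over a compact Riemann surface $N$, where $\deg\mathcal L=k\ge1$. If $N$ is the sphere, assume that $k\ge35$. We prove that $M_k$ carries a critical metric of $\mathcal R$ which has positive constant scalar curvature and is neither Einstein nor Bach-flat (Theorem 7.1). The critical values tend to infinity with $k$, while the diffeomorphism type of $M_k$ depends only on the parity of $k$. Thus $\mathcal R$ has infinitely many critical values on every ruled surface, in particular on $S^2\times S^2$ and on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. The same holds for $\mathcal F_t$ with $0<t<1$. If $k\le-\chi(N)$, we obtain such critical metrics for every $t>0$, which includes the $L^2$ norm of the Ricci tensor.

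We start from the method by which Jelonek [J] constructed Gray metrics on these bundles. He uses the metrics of Bérard Bergery [Ber], which are Hermitian for both orientations, and changes the independent variable so that the curvature depends linearly on one profile function. The topology then enters through a single real parameter. In dimension four these metrics are conformally Kähler for both orientations (see [A-C-G], [N-W]), so the Weyl energy is quadratic in the profile. In contrast to [J], our equations are nonlinear, and we solve them by minimization, using a strict energy inequality as Aubin did in the Yamabe problem. We show that a minimizing sequence can degenerate only at Weyl energy at least $8\pi^2k$, and that the infimum is smaller than this number.

Our metrics minimize only within the class of Bérard Bergery metrics. We do not decide whether $\mathcal R$ has absolute minima outside the two classical classes, and the bound $35$ is not claimed to be sharp.

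**1. Quadratic curvature functionals.** Let $(M,g)$ be a compact oriented Riemannian four-manifold with Ricci tensor $\rho$, and put $\rho_0=\rho-\frac\tau4g$. We take the norms of $R$ and $W$ as endomorphisms of $\Lambda^2$. Then (see [Bes], [L-1])
$$|R|^2=|W|^2+\tfrac12|\rho_0|^2+\tfrac1{24}\tau^2,\qquad 8\pi^2\chi(M)=\int_M\big(|W|^2-\tfrac12|\rho_0|^2+\tfrac1{24}\tau^2\big)dv.\tag{1.1}$$
Consequently,
$$\mathcal R=2\mathcal F_1-8\pi^2\chi(M),\qquad \int_M|\rho|^2dv=2\mathcal F_4-16\pi^2\chi(M).\tag{1.2}$$
We normalize the Bach tensor $B$ so that $-B$ is the gradient of $\int|W|^2dv$. It vanishes for conformally Einstein metrics and for half conformally flat metrics.

Write $x_+=\max(x,0)$. The comparison of $\int\tau^2dv$ with the normalized total scalar curvature, which is standard in the study of the Yamabe invariant, leads to the auxiliary functional
$$\mathcal G_t(g)=\int_M|W|^2dv+\frac t{24}\,\frac{\big(\int_M\tau\,dv\big)_+^2}{\operatorname{vol}(M,g)}.$$

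**Proposition 1.1.** *Let $t>0$.*

(a) *We have $\mathcal F_t(g)\ge\mathcal G_t(g)$, with equality if $\tau$ is a positive constant.*

(b) *A metric of constant scalar curvature is critical for $\mathcal F_t$ if and only if*
$$B+\tfrac t{12}\,\tau\rho_0=0.\tag{1.3}$$

*Proof.* Part (a) is the Cauchy–Schwarz inequality. For constant $\tau$ the gradient of $\int\tau^2dv$ equals $-2\tau\rho+\frac12\tau^2g=-2\tau\rho_0$ ([Bes, 4.H]), which gives (b). ◇

**2. Construction of metrics on sphere bundles.** Fix a closed connected oriented surface $N$ and an integer $k\ge1$, and put
$$\kappa=\frac{\chi(N)}k.$$
By the Gauss–Bonnet theorem, $N$ has a metric $h$ of constant curvature $\kappa$ and area $2\pi k$. Let $\omega$ be its area form. There is a principal $\mathbb R/2\pi\mathbb Z$-bundle $P\to N$ with a connection form $\theta$ such that $d\theta=\omega$; we omit pull-backs from the notation. The manifold $M_k=P\times_{S^1}S^2$ has Euler characteristic $2\chi(N)$. It is diffeomorphic to $S^2\times N$ for even $k$, and to the nontrivial oriented $S^2$-bundle over $N$ for odd $k$.

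On $(0,L)\times P$ consider the metrics
$$g=dr^2+f(r)^2\theta^2+u(r)^2h.\tag{2.1}$$
A dot will denote $d/dr$. Such a metric extends smoothly to $M_k$ when the following conditions hold ([Ber], [J, Section 3]). The function $u$ is smooth and positive on $[0,L]$ and even at both ends. The function $f$ is smooth on $[0,L]$, positive on $(0,L)$ and odd at both ends, with $\dot f(0)=1$ and $\dot f(L)=-1$. We denote this class of metrics by $\mathcal M_k$, allowing any $L>0$ and any reparametrization of the interval.

**Proposition 2.1.** *The metrics of class $\mathcal M_k$ are exactly the metrics*
$$g=u^2\hat g,\qquad \hat g=\frac{dz^2}{\varphi}+\varphi\,\theta^2+h,\qquad z\in(-l,l),\tag{2.2}$$
*where $l>0$, the functions $u(z),\varphi(z)$ are smooth on $[-l,l]$, $u>0$ on $[-l,l]$, $\varphi>0$ on $(-l,l)$, and*
$$\varphi(\pm l)=0,\qquad \varphi'(\pm l)=\mp2.\tag{2.3}$$

*Proof.* Given (2.1), define $z$ by $dz=fu^{-2}dr$, with range $[-l,l]$, and put $\varphi=f^2/u^2$. Then (2.2) holds. At each end $z$ is an even function of $r$ with $\ddot z\ne0$. By Whitney's theorem on even functions, $u$ and $\varphi$ are therefore smooth functions of $z$ up to the ends. The identity $\varphi'=2\dot f-2f\dot u/u$ gives (2.3).

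Conversely, given (2.2), define $r\in[0,L]$ by $dr=u\varphi^{-1/2}dz$. Then $\dot z^2=\varphi/u^2$, so $\ddot z=\frac12(\varphi/u^2)'$, and $\dot z=0$ at both ends. By uniqueness for this second order equation, $z(r)$ is smooth and even at both ends. Hence $u$ is even there and $f=u\sqrt\varphi=u^2\dot z$ is odd. At the ends $\dot f=\frac12\varphi'$, as required. ◇

The next statement is an instance of the principle of symmetric criticality [P]. We include a proof because our symmetries are only local.

**Proposition 2.2.** *If $g$ minimizes $\mathcal F_t$ in $\mathcal M_k$, then $g$ is a critical point of $\mathcal F_t$ on the space of all metrics on $M_k$.*

*Proof.* The gradient $T$ of $\mathcal F_t$ at $g$ is a symmetric tensor invariant under all local isometries of $g$. An isometry between two discs in $N$ takes $\omega$ to $\pm\omega$. By the Poincaré lemma it lifts to a local diffeomorphism of $P$ taking $\theta$ to $\pm\theta$, and the lift is unique up to the circle action.

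These lifts are local isometries of $g$, and they act transitively on each level set of $z$. The stabilizer of a point is $O(2)$. It acts trivially on $dz$, by the determinant on $\theta$, and in the standard way on the horizontal plane. Hence
$$T=\alpha(z)dz^2+\beta(z)\theta^2+\gamma(z)h.$$
If $\eta(z)\ge0$ is smooth with compact support in $(-l,l)$, then $g+\epsilon\eta T\in\mathcal M_k$ for small $|\epsilon|$. Thus $\int\eta|T|^2dv=0$. It follows that $T$ vanishes on a dense set, and so everywhere. ◇

**3. The scalar curvature and the Weyl tensor.** The volume form of $\hat g$ is $dz\wedge\theta\wedge\omega$, and $\int_P\theta\wedge\omega=4\pi^2k$. The Laplacian of a function $v(z)$ is $(\varphi v')'$.

By O'Neill's formulae (see [Bes, Chapter 9] or [J, Section 6]), the metric (2.1) with $u=1$ has scalar curvature $2\kappa-2\ddot f/f-\frac12f^2$. In this case $f^2=\varphi$ and $\ddot f=\frac12f\varphi''$. Thus the scalar curvature of $\hat g$ is
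$$\sigma=2\kappa-\varphi''-\tfrac12\varphi,\tag{3.1}$$
and that of $u^2\hat g$ is
$$\tau=u^{-3}\big(-6(\varphi u')'+\sigma u\big).\tag{3.2}$$

Let us write, with all integrals taken over $(-l,l)$,
$$A(\varphi)=\int\big((\varphi''+2\varphi-2\kappa)^2+9\varphi'^2\big)dz,\qquad Q(\varphi,u)=\frac{\int(6\varphi u'^2+\sigma u^2)\,dz}{\big(\int u^4dz\big)^{1/2}},\tag{3.3}$$
$$E_t(\varphi,u)=2A(\varphi)+t\,Q(\varphi,u)_+^2.\tag{3.4}$$

**Proposition 3.1.** *Every metric $g=u^2\hat g$ of class $\mathcal M_k$ is conformally Kähler for both orientations, and*
$$\int_{M_k}|W|^2dv=\frac{\pi^2k}3A(\varphi),\qquad \mathcal G_t(g)=\frac{\pi^2k}6E_t(\varphi,u).\tag{3.5}$$

*Proof.* Let $\zeta$ be a local holomorphic coordinate on $N$. Let $J_+$ be the almost complex structure whose $(1,0)$-forms are spanned by $dz/\varphi+i\theta$ and $d\zeta$. Define $J_-$ in the same way with $d\bar\zeta$ in place of $d\zeta$. Both structures are integrable, because $d(dz/\varphi+i\theta)=i\omega$ is a multiple of $d\zeta\wedge d\bar\zeta$.

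The metric $e^{\pm z}\hat g$ is Hermitian for $J_\pm$, with fundamental form
$$e^{\pm z}(dz\wedge\theta\pm\omega)=\pm d(e^{\pm z}\theta).$$
These forms are closed, extend smoothly to $M_k$, and induce opposite orientations. So both metrics are Kähler. By (3.1) and (3.2), their scalar curvatures are
$$\tau_\pm=-e^{\mp z}(\varphi''\pm3\varphi'+2\varphi-2\kappa).$$

On a Kähler surface with the complex orientation, $|W^+|^2=\tau^2/24$ ([D]). The densities $|W^\pm|^2dv$ are conformally invariant. Adding the two contributions, we get
$$|W|^2dv=\tfrac1{12}\big((\varphi''+2\varphi-2\kappa)^2+9\varphi'^2\big)\,dz\wedge\theta\wedge\omega.$$
This proves the first formula. By (3.2) and integration by parts,
$$\int\tau\,dv=4\pi^2k\int(6\varphi u'^2+\sigma u^2)dz,\qquad \operatorname{vol}(M_k,g)=4\pi^2k\int u^4dz,$$
and the second formula follows. ◇

**4. Estimates of the Weyl energy.** By a *profile* we mean a function $\varphi\ge0$ in the Sobolev space $H^2(-l,l)$, for some $l>0$, which satisfies (2.3). We call it *positive* if $\varphi>0$ on $(-l,l)$. Note that $H^2(-l,l)\subset C^1[-l,l]$.

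**Proposition 4.1.** *Every profile satisfies*
$$A(\varphi)=16\kappa+\int\big(\varphi''^2+5\varphi'^2+4(\varphi-\kappa)^2\big)dz\ \ge\ 16\kappa+8\sqrt5.\tag{4.1}$$
*If $A(\varphi)<24$, then $\varphi$ is positive and*
$$\frac8{24-16\kappa}\le l\le\frac{3(24-16\kappa)}{2\,(24-A(\varphi))}.\tag{4.2}$$

*Proof.* By (2.3) we have $\int\varphi''(\varphi-\kappa)dz=4\kappa-\int\varphi'^2dz$, which gives the equality in (4.1). Next, $\varphi''^2+5\varphi'^2\ge\sqrt5\,|(\varphi'^2)'|$. The function $\varphi'^2$ equals $4$ at both ends and vanishes somewhere between them. This gives the inequality in (4.1).

Put $\Phi=\varphi'^2+2(\varphi-\kappa)^2$. Then $\Phi'=2\varphi'(\varphi''+2\varphi-2\kappa)$, so the integrand of $A$ in (3.3) is at least $3|\Phi'|$. Since $\Phi(\pm l)=4+2\kappa^2$, we obtain
$$A(\varphi)\ge24+12\kappa^2-6\Phi(z_0)\qquad\text{for every }z_0\in[-l,l].\tag{4.3}$$
If $\varphi(z_0)=0$ at an interior point, then $\varphi'(z_0)=0$, because $\varphi\ge0$. Hence $\Phi(z_0)=2\kappa^2$ and $A(\varphi)\ge24$.

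Now assume that $A(\varphi)<24$. Then $\varphi$ is positive, and the integral in (4.1) is less than $24-16\kappa$. Since $\int\varphi''dz=-4$, we have $\int\varphi''^2dz\ge8/l$, which gives the lower bound for $l$. Moreover $\int\Phi\,dz\le\frac12(24-16\kappa)$, so $\Phi(z_0)\le(24-16\kappa)/(4l)$ at some point $z_0$. Substituting this in (4.3), we get the upper bound. ◇

Put $\delta(z)=l-|z|$. Let $V$ be the Hilbert space of functions $u\in H^1_{loc}(-l,l)$ with
$$\|u\|_V^2=\int(\delta u'^2+u^2)dz<\infty.$$
A positive profile is bounded above and below by positive multiples of $\delta$.

**Lemma 4.2.** *The space $V$ is compactly embedded in $L^p(-l,l)$ for every $p<\infty$.*

*Proof.* We have $|u(0)|\le C\|u\|_V$. The Cauchy–Schwarz inequality, applied to $\int_0^zu'$, then gives
$$|u(z)|\le C\|u\|_V\big(1+\log(l/\delta(z))\big)^{1/2}.$$
The right-hand side belongs to every $L^p$ with $p<\infty$. A bounded sequence in $V$ has a subsequence which converges uniformly on compact subintervals, and the dominated convergence theorem finishes the proof. ◇

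For a positive profile we have $\sigma\in L^2$. Hence $Q(\varphi,u)$ is defined for every nonzero $u\in V$, and $Q(\varphi,u)\ge-\|\sigma\|_{L^2}$.

**5. Minimizers of the reduced functional.** Fix $t>0$. Let $\mu_t$ be the infimum of $E_t(\varphi,u)$ over all positive profiles $\varphi$, with arbitrary $l$, and all nonzero $u\in V$. In this section and the next we assume that
$$\mu_t<48.\tag{5.1}$$
This inequality will be checked in Section 7.

**Proposition 5.1.** *The infimum $\mu_t$ is attained by a pair $(\varphi,u)$ such that $u\ge0$, $\int u^4dz=1$, and $u$ minimizes $Q(\varphi,\cdot)$.*

*Proof.* Take a minimizing sequence $(\varphi_j,u_j)$ on intervals $[-l_j,l_j]$, with $\int u_j^4dz=1$. By (5.1) we may assume that $E_t(\varphi_j,u_j)\le48-2\epsilon$ for some $\epsilon>0$. Then $A(\varphi_j)\le24-\epsilon$. By (4.2), after passing to a subsequence, $l_j\to l\in(0,\infty)$. We identify the intervals with $[-l,l]$ by dilations. This only multiplies the terms of the integrals, and the boundary slopes, by constants tending to $1$.

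By (4.1) the sequence $\varphi_j$ is bounded in $H^2$. A subsequence converges weakly in $H^2$ and strongly in $C^1$ to a profile $\varphi$, and
$$A(\varphi)\le\liminf A(\varphi_j)<24.$$
By Proposition 4.1, $\varphi$ is positive. Its zeros at $\pm l$ are simple and are shared by all $\varphi_j$. So the $C^1$ convergence implies that $\varphi_j/\varphi\to1$ uniformly. Moreover, the functions $\sigma_j$ given by (3.1) converge to $\sigma$ weakly in $L^2$.

We have $Q(\varphi_j,u_j)\le\sqrt{48/t}$, and therefore
$$6\int\varphi_ju_j'^2dz\le\sqrt{48/t}+\|\sigma_j\|_{L^2}.$$
Thus $u_j$ is bounded in $V$. By Lemma 4.2 a subsequence converges to some $u$, weakly in $V$ and strongly in $L^4$. In particular $\int u^4dz=1$ and $u_j^2\to u^2$ in $L^2$. It follows that
$$\int\sigma_ju_j^2dz\to\int\sigma u^2dz,\qquad\int\varphi u'^2dz\le\liminf\int\varphi_ju_j'^2dz.$$
Hence $Q(\varphi,u)\le\liminf Q(\varphi_j,u_j)$, and $E_t(\varphi,u)=\mu_t$.

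The same argument with $\varphi$ fixed shows that $Q(\varphi,\cdot)$ attains its infimum. Replacing $u$ by the absolute value of a normalized minimizer does not increase $E_t$. ◇

From now on $(\varphi,u)$ is this pair, and $Y=Q(\varphi,u)$.

**Proposition 5.2.** *We have $Y>0$.*

*Proof.* Suppose that $Y\le0$. We use two kinds of variations, both of which preserve the class of positive profiles. The first replaces $\varphi$ by $\varphi+\epsilon\eta$, where $\eta\in C_c^\infty(-l,l)$, and keeps $u$. The second transports $\varphi$ and $u$ by the map $z\mapsto z+\epsilon\xi(z)$, where $\xi'\in C_c^\infty(-l,l)$, and then recentres the interval.

In both cases $Q$ changes by $O(\epsilon)$, so $Q_+^2=O(\epsilon^2)$. By minimality, the first variation of $A$ vanishes.

By (4.1), the first kind of variation gives
$$\varphi''''-5\varphi''+4(\varphi-\kappa)=0.\tag{5.2}$$
In particular $\varphi$ is smooth. The function $\psi(z)=\varphi(z)-\varphi(-z)$ solves the corresponding homogeneous equation, and $\psi=\psi'=0$ at $\pm l$. Integration by parts gives $\int(\psi''^2+5\psi'^2+4\psi^2)dz=0$. Thus $\varphi$ is even, and
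$$\varphi=\kappa+a\cosh z+b\cosh2z$$
for some $a,b\in\mathbb R$.

Under the second kind of variation, the first variations of $dz$, $\varphi'$ and $\varphi''$ are $\xi'dz$, $-\xi'\varphi'$ and $-2\xi'\varphi''-\xi''\varphi'$ respectively. After one integration by parts, (4.1) yields
$$\int\big(2\varphi'\varphi'''-\varphi''^2-5\varphi'^2+4(\varphi-\kappa)^2\big)\xi'\,dz=0.$$
Here $\xi'$ is an arbitrary test function, so the expression in brackets vanishes identically. At $z=0$ it equals $4(a+b)^2-(a+4b)^2=3(a^2-4b^2)$. Consequently,
$$\varphi=\kappa+b(\cosh2z\pm2\cosh z).$$
These are the Bach-flat profiles which appear, in other coordinates, in [H-S] and [T].

Since $-2=\varphi'(l)=2b(\sinh2l\pm\sinh l)$, we have $b<0$. Then (3.1) gives
$$\sigma=\tfrac32\varphi-\big(\varphi''+2(\varphi-\kappa)\big)=\tfrac32\varphi+6|b|(\cosh2z\pm\cosh z)>0\quad\text{on }(-l,l).$$
Hence $Y=Q(\varphi,u)>0$, a contradiction. ◇

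**6. Solutions of the Euler–Lagrange equations.** We now prove that the minimizer defines a smooth metric on $M_k$.

**Proposition 6.1.** *The functions $\varphi$ and $u$ are smooth on $[-l,l]$, the function $u$ is positive on $[-l,l]$, and*
$$-6(\varphi u')'+\sigma u=Yu^3.\tag{6.1}$$

*Proof.* Put $G=\sigma u-Yu^3$. By Lemma 4.2, $G\in L^{3/2}$. Varying $u$ by arbitrary functions in $C^\infty[-l,l]\subset V$, we obtain (6.1) together with the boundary conditions $(\varphi u')(\pm l)=0$. Thus
$$6\varphi(z)u'(z)=\int_{-l}^zG\,dz=-\int_z^lG\,dz.\tag{6.2}$$

Since $Y>0$, varying $\varphi$ by functions in $C_c^\infty(-l,l)$ gives, in the sense of distributions,
$$2\big(\varphi''''-5\varphi''+4(\varphi-\kappa)\big)+tY\big(6u'^2-(u^2)''-\tfrac12u^2\big)=0.$$
With $w=2\varphi''-tYu^2$ this reads
$$w''=10\varphi''-8(\varphi-\kappa)-tY\big(6u'^2-\tfrac12u^2\big).\tag{6.3}$$

The profile $\varphi$ is comparable to $\delta$. So (6.2) and Hardy's inequality show that $u'\in L^p$ whenever $G\in L^p$ and $1<p<\infty$. Taking $p=3/2$, we see that $u$ is continuous on $[-l,l]$. Then $G\in L^2$, and hence $u'\in L^2$. The right-hand side of (6.3) is now integrable, so $w\in C^1[-l,l]$. It follows that $\varphi\in C^2[-l,l]$.

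Assume that $\varphi\in C^{m+2}[-l,l]$ and $u\in C^m[-l,l]$ for some $m\ge0$. Then $G\in C^m[-l,l]$. On $[-l,l)$, formula (6.2) can be written as
$$6u'(z)=\frac{z+l}{\varphi(z)}\int_0^1G\big(-l+s(z+l)\big)\,ds.$$
The function $\varphi(z)/(z+l)$ is positive and of class $C^{m+1}$ on $[-l,l)$. A similar formula holds at the other end. Thus $u\in C^{m+1}[-l,l]$. By (6.3), $w\in C^{m+2}[-l,l]$, and therefore $\varphi''=\frac12(w+tYu^2)\in C^{m+1}[-l,l]$. By induction both functions are smooth.

By Proposition 2.1, $\hat g$ is now a smooth metric on $M_k$, and $u$ is a smooth function on $M_k$. It is nonnegative, not identically zero, and satisfies the linear equation $6\Delta_{\hat g}u=(\sigma-Yu^2)u$. By the strong maximum principle, $u>0$. ◇

**Theorem 6.2.** *If $\mu_t<48$, then $M_k$ carries a metric $g\in\mathcal M_k$ of positive constant scalar curvature which is critical for $\mathcal F_t$ among all metrics, and $\mathcal F_t(g)=\frac{\pi^2k}6\mu_t$.*

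*Proof.* By Propositions 6.1 and 2.1, the metric $g=u^2\hat g$ belongs to $\mathcal M_k$. By (3.2), (6.1) and Proposition 5.2, its scalar curvature is the constant $Y>0$. For every $g'\in\mathcal M_k$, Propositions 1.1(a) and 3.1 give
$$\mathcal F_t(g')\ge\mathcal G_t(g')\ge\frac{\pi^2k}6\mu_t=\mathcal G_t(g)=\mathcal F_t(g).$$
Now apply Proposition 2.2. ◇

**7. Existence of critical metrics on ruled surfaces.** It remains to find pairs $(\varphi,u)$ with $E_t(\varphi,u)<48$. Note that $E_t\le E_1$ for $t\le1$.

**The case $-\frac12\le\kappa\le\frac2{35}$, $t\le1$.** Let $\cosh l=2$, so that $\sinh l=\sqrt3$ and $l<1.32$. Put $c=\frac2{9\sqrt3}$ and
$$\varphi=c\,(7\cosh z-2\cosh2z)=c\,(2-\cosh z)(1+4\cosh z),\qquad u^2=S=\frac1{\cosh z}.$$
Then $\varphi$ is a positive profile, $\varphi''(\pm l)=-42c$ and $\int\varphi\,dz=\frac43$. Since $\varphi''''-5\varphi''+4\varphi=0$, we have
$$\int(\varphi''^2+5\varphi'^2+4\varphi^2)dz=\big[\varphi'\varphi''\big]_{-l}^{l}=168c.$$
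By (4.1),
$$A(\varphi)=168c+\tfrac{16}3\kappa+8l\kappa^2.$$

Next, $6u'^2=\frac32(S-S^3)$ and $S''=S-2S^3$. Hence $6u'^2-(u^2)''-\frac12u^2=\frac12S^3$. We also have
$$\int S\,dz=\frac{2\pi}3,\qquad\int S^2dz=\sqrt3,\qquad\int S^3dz=\frac{\sqrt3}4+\frac\pi3,$$
and $\varphi S^3=c(7S^2-4S+2S^3)$. Integrating the term $-\varphi''u^2$ twice by parts, we get
$$\int(6\varphi u'^2+\sigma u^2)dz=4S(l)+\frac12\int\varphi S^3dz+2\kappa\int S\,dz=\frac{17}6-\pi c+\frac{4\pi}3\kappa.$$
Consequently,
$$E_1(\varphi,u)=336c+\frac{32}3\kappa+16l\kappa^2+\frac1{\sqrt3}\Big(\frac{17}6-\pi c+\frac{4\pi}3\kappa\Big)_+^2.\tag{7.1}$$

The right-hand side is a convex function of $\kappa$, so it is enough to estimate it at the two ends of the interval. We have $336c<43.12$ and $\frac{17}6-\pi c<2.431$. For $\kappa=\frac2{35}$ the four terms of (7.1) are less than $43.12$, $0.61$, $0.07$ and $4.12$ respectively, so $E_1<47.92$. For $\kappa=-\frac12$ the second and third terms have the negative sum $4l-\frac{16}3$, and the last term is less than $0.07$, so $E_1<43.2$. Thus (5.1) holds.

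**The case $\kappa\le-\frac12$, $t\le1$.** Take $\varphi=(l^2-z^2)/l$ and $u=1$, and write $m=1+\kappa l$. From (4.1) and (3.3) we obtain
$$A(\varphi)=\frac{8m^2}l+24l-\frac{32}3ml+\frac{64}{15}l^3,\qquad Q(\varphi,1)=\frac{4m-\frac23l^2}{\sqrt{2l}}.\tag{7.2}$$
Choose $l=1/(1-\kappa)$. Then $m=l\le\frac23$, and therefore $A(\varphi)<32l$ and $Q_+^2\le8l$. Hence
$$\mu_t\le\mu_1<\frac{72}{1-\kappa}\le48.\tag{7.3}$$

**The case $\kappa\le-1$, $t>0$.** In (7.2) choose $l=3\kappa+\sqrt{9\kappa^2+6}$. Then $m=l^2/6$ and $0<l\le\sqrt{15}-3<0.9$. It follows that $Q=0$ and
$$A(\varphi)=24l+\frac{122}{45}l^3<24.$$
Thus (5.1) holds for every $t>0$.

We can now prove the main result.

**Theorem 7.1.** *Let $N$ be a closed connected oriented surface, let $k\ge1$ be an integer and let $t>0$. Assume one of the following:*

(a) *$t\le1$, and $k\ge35$ if $N$ is the sphere;*

(b) *$k\le-\chi(N)$.*

*Then $M_k$ carries a smooth metric $g$ which is critical for $\mathcal F_t$, has positive constant scalar curvature, and is neither Einstein nor Bach-flat. It is conformally Kähler for both orientations, and*
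$$\frac{8\pi^2}3\big(\sqrt5\,k+2\chi(N)\big)\le\mathcal F_t(g)<8\pi^2k.\tag{7.4}$$

*Proof.* Under (a) we have $\kappa\le\frac2{35}$, and under (b) we have $\kappa\le-1$. By the three cases above, $\mu_t<48$. Theorem 6.2 gives a critical metric $g$ of positive constant scalar curvature with $\mathcal F_t(g)<8\pi^2k$. It is conformally Kähler for both orientations by Proposition 3.1.

By (3.5) and (4.1),
$$\int|W|^2dv\ge\frac{8\pi^2}3\big(\sqrt5\,k+2\chi(N)\big),$$
which completes the proof of (7.4). Since $\chi(M_k)=2\chi(N)$, formula (1.1) yields
$$\frac12\int|\rho_0|^2dv\ge\int|W|^2dv-16\pi^2\chi(N)\ge\frac{8\pi^2}3\big(\sqrt5\,k-4\chi(N)\big)>0.$$
Thus $g$ is not Einstein. By (1.3), $B=-\frac t{12}\tau\rho_0$ does not vanish identically. ◇

**Corollary 7.2.** *Let $M$ be an oriented $S^2$-bundle over a closed oriented surface, for example $S^2\times S^2$ or $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. Then $M$ carries a sequence of critical metrics of $\mathcal R=\int|R|^2dv$, of positive constant scalar curvature, whose critical values tend to infinity. None of these metrics is conformally Einstein or half conformally flat.*

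*Proof.* The manifold $M$ is diffeomorphic to $M_k$ for all $k\ge1$ of one parity. Apply Theorem 7.1 with $t=1$, and use (1.2) and (7.4). The last assertion holds because the metrics are not Bach-flat. ◇

**Corollary 7.3.** *If $N$ has genus at least two, then both oriented $S^2$-bundles over $N$ carry non-Einstein critical metrics of $\int|\rho|^2dv$ with positive constant scalar curvature.*

*Proof.* Apply Theorem 7.1(b) with $t=4$ and $k=1,2$, and use (1.2). ◇

*Remark.* On $S^2\times T^2$ the infimum of $\mathcal R$ is zero, as one sees by shrinking the torus. It is not attained, since this manifold has no flat metric. Nevertheless $\mathcal R$ has infinitely many critical values there.

If $N$ has genus $p\ge2$, the minimum of $\mathcal R$ on $M=S^2\times N$ is $-8\pi^2\chi(M)$, attained by the product of metrics of curvatures $1$ and $-1$. By Theorem 6.2 and (7.3), our metric with $k=2$ exceeds this minimum by a positive amount less than $48\pi^2/p$. So there is no gap, independent of the manifold, between the minimum of $\mathcal R$ and its other critical values.
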